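\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Extremal points]{Extremal points and boundary regularity of holomorphic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H40, 32W05, 32V10}

\begin{document}

\begin{abstract}
We show that a biholomorphic map between bounded domains in $\cx^n$ with smooth boundaries extends to a diffeomorphism of the closures as soon as it and its inverse are H\"older continuous of some positive order, and that a Lipschitz proper holomorphic map between such domains is smooth up to the boundary. Pseudoconvexity, finite type and Condition~R are not assumed. In particular, a biholomorphism that identifies the $L^2$-forms of two such domains identifies their Sobolev--Dolbeault complexes of all orders.
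\end{abstract}
\maketitle

\section{Introduction}

Much of the interest in Sobolev estimates for the $\dbar$-problem comes from a question about mappings. Does every biholomorphic, or proper holomorphic, map between bounded domains in $\cx^n$ with smooth boundaries extend smoothly to the boundary? Fefferman \cite{Fef74} proved this for biholomorphisms of strictly pseudoconvex domains. The generalizations in \cite{BL80,Bel81,BC82,DF82} rest on Condition~R, which asks that the Bergman projection preserve smoothness up to the boundary. This condition holds on many pseudoconvex domains (see \cite{BS99}), but it fails on some smooth domains, both non-pseudoconvex \cite{Bar84} and pseudoconvex \cite{Chr96}. The question for arbitrary smooth domains is the first problem in the survey \cite{DP98}.

On non-pseudoconvex domains Sobolev spaces enter in a second way. Chakrabarti and Harrington \cite{CH20} showed that on an annulus even the $L^2$-solvability of $\dbar$ is governed by Dolbeault complexes of other Sobolev orders. These complexes depend on the smooth structure of the closure, so it is not clear that two domains with the same $L^2$-theory have the same Sobolev theory. Our results show that they do. By a \emph{smooth domain} we mean a bounded domain in $\cx^n$, $n\geq2$, with $\mathcal{C}^\infty$ boundary.

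\begin{cor}[to Theorem~\ref{thm-holder} below]\label{cor-intro}
For a biholomorphism $F:D\to D'$ of smooth domains, the following are equivalent.
\begin{enumerate}
\item $F^*:L^2_{p,q}(D')\to L^2_{p,q}(D)$ is an isomorphism for all $p,q$.
\item For one integer $s>n$, $F^*$ maps $H^{0,0}_{W^s}(D')$ onto $H^{0,0}_{W^s}(D)$.
\item For all integers $s$ and all $p$, $F^*$ gives isomorphisms of complexes $A^{p,*}_{W^s}(D')\to A^{p,*}_{W^s}(D)$ and $A^{p,*}_{c,W^s}(D')\to A^{p,*}_{c,W^s}(D)$.
\item $F$ extends to a $\mathcal{C}^\infty$ diffeomorphism $\ol D\to\ol{D'}$.
\end{enumerate}
\end{cor}

The notation is that of \cite{CH20}. The complex $A^{p,*}_{W^s}(D)$ consists of the forms $f$ such that $f$ and $\dbar f$ have coefficients in $W^s(\ol D)$. The complex $A^{p,*}_{c,W^s}(D)$ is its counterpart for currents supported in $\ol D$, and $H^{0,0}_{W^s}(D)$ is the space of holomorphic functions in $W^s(\ol D)$.

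Our main result reduces the extension problem for biholomorphisms of arbitrary smooth domains to a H\"older estimate, with any exponent.

\begin{thm}\label{thm-holder}
Let $F:D\to D'$ be a biholomorphism of smooth domains. If $F$ and $F^{-1}$ are H\"older continuous of some order $\alpha>0$, then $F$ extends to a $\mathcal{C}^\infty$ diffeomorphism of $\ol D$ onto $\ol{D'}$.
\end{thm}

A second result, which is also the last step in the proof of the first, allows the map to branch.

\begin{thm}\label{thm-lip}
Let $F:D\to D'$ be a proper holomorphic map between smooth domains in $\cx^n$. If $F$ is Lipschitz, then $F\in\mathcal{C}^\infty(\ol D)$.
\end{thm}

Statements in which some initial regularity implies smoothness are known as reflection principles. Nirenberg, Webster and Yang \cite{NWY80} and Pinchuk and Hasanov \cite{PH87} proved them for strictly pseudoconvex boundaries. Bell \cite{Bel88} and Bell and Catlin \cite{BC88} treated pseudoconvex boundaries of finite type. Diederich and Pinchuk \cite{DP03} dispensed with pseudoconvexity for real-analytic boundaries. The preprint \cite{Kra12} states a result for pseudoconvex domains under a Lipschitz-type hypothesis on the map; we do not use it. In Theorems~\ref{thm-holder} and \ref{thm-lip} the Levi form may change signature and vanish to infinite order, and the boundary may contain complex varieties or open Levi-flat pieces.

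The key ingredient is the choice of the point at which to estimate. Let $\delta$ be the distance to the boundary. If a derivative $h$ of the map grows too fast, we maximize a regularization of $\delta^m|h|e^{\lambda|z|^2}$, with $\lambda$ large. At such an \emph{extremal point} the Levi form is at least $c\lambda\delta$, whatever the domain. Nearby, $h$ is controlled by its value at that point, with constants independent of $\lambda$. A local estimate that gains a power of $1/\lambda$ then gives a contradiction. This is a quantitative form of the fact that the Shilov boundary lies in the closure of the strictly pseudoconvex points (see \cite{Bas77}), and the weight is the one used by Kohn \cite{Koh73}. The local estimates are reflection arguments for the conormal along discs attached to the boundary, in the tradition of Webster \cite{Web78} and Lempert \cite{Lem81}.

Section~\ref{sec-extremal} introduces extremal points, together with a substitute for the Hopf lemma that needs no pseudoconvexity. Section~\ref{sec-proofs} proves the two theorems. Section~\ref{sec-applications} proves Corollary~\ref{cor-intro}, shows that one Sobolev estimate can replace Condition~R in the theorem of Bell and Ligocka, and treats CR homeomorphisms of compact hypersurfaces. An appendix contains two real-variable lemmas.

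The theorems are necessarily global. If $g$ is holomorphic for $\im w>0$ and only finitely smooth up to the real axis, then $(z,w)\mapsto(z+g(w),w)$ is a finitely smooth automorphism of the closed half-space. The same formula gives examples on the product of an elliptic curve and a disc, so the strictly plurisubharmonic function $|z|^2$ is essential too. We do not prove that every biholomorphism of smooth domains is H\"older continuous. By Theorem~\ref{thm-holder}, that is all that remains of the extension problem for biholomorphisms.

\section{Extremal points and analytic discs}\label{sec-extremal}

\subsection{Notation}\label{sec-notation}
Let $\rho$ be a smooth defining function of $D$ that equals the signed distance near $bD$, and put $\delta=-\rho$. For $x$ near $bD$, let $\nu(x)\in\cx^n$ be the outer unit normal at the nearest boundary point, so that $\partial\rho(\nu)=\frac12$. We write
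\[
T_x=\ker\partial\rho_x,\qquad L_x(\xi,\eta)=\sum\rho_{j\bar k}(x)\xi_j\ol{\eta_k},\qquad \partial_\xi=\sum\xi_j\frac{\partial}{\partial z_j}.
\]
The corresponding objects on $D'$ carry a prime. For a holomorphic map $g$, the vector of its derivatives of order $k$ is $\nabla^kg$, and its Jacobian matrix is $dg$. Finally, $Q_r=\{w=u+iv:|w|<r,\ v>0\}$.

A vector $\xi$ is \emph{transversal} at $z_0\in bD$ if $|\xi-\nu(z_0)|\le\frac12$. For $x_0\in bD$ close to $z_0$, the line $x_0+\cx\xi$ then cuts $D$, near $x_0$, in a smoothly bounded plane region. By boundary regularity of Riemann maps, a neighborhood of $x_0$ in this region has a conformal parametrization
\[
\Gamma(w)=x_0+\gamma(w)\xi,\qquad w\in Q_{r_0},\quad\gamma(0)=0,
\]
which is smooth up to the diameter and maps the diameter into $bD$. We call $\Gamma$ the \emph{slice} at $x_0$ in the direction $\xi$. The radius $r_0$ and the bounds for all derivatives of $\gamma$ can be taken uniform, with $|\gamma'|\approx1$ and $\delta(\Gamma(w))\approx v$. Every $x\in D$ close to $z_0$ lies on a slice in the direction $\xi$ with $|x-x_0|\le C\delta(x)$.

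\subsection{Extremal points}
Let $\psi$ denote either $|z|^2$ or $|z|^2+|F|^2$, where $F$ is holomorphic on $D$ and continuous on $\ol D$.

\begin{prop}\label{prop-extremal}
Let $0<m<m_1$. Let $h$ be a vector-valued holomorphic function on $D$ such that $\delta^m|h|$ is unbounded and $\delta^{m_1}|h|\to0$ at $bD$. For every $\lambda\ge1$ there is a sequence of points $a\in D$ and of smooth positive functions $\chi$ on $(0,\infty)$, with
\[
\chi(v)\le v^m,\qquad m\le v\chi'(v)/\chi(v)\le m_1,
\]
such that $\chi(\delta)|h|e^{\lambda\psi}$ attains its maximum over $D$ at $a$. With $t=\delta(a)$, the following hold.
\begin{enumerate}
\item Along the sequence, the maximum value and $t^m|h(a)|$ tend to infinity, and $t\to0$.
\item There is $r_\lambda>0$ such that on $D\cap B(a,r_\lambda)$
\[
|h|\le2|h(a)|\max\{(t/\delta)^m,(t/\delta)^{m_1}\}.
\]
\item $L_a(\eta,\eta)\ge\lambda t|\eta|^2/m_1$ for $\eta\in T_a$.
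\end{enumerate}
\end{prop}

\begin{proof}
Take $\chi(v)=v^m\bigl(v/(v+\sigma)\bigr)^{m_1-m}$ and let $\sigma\downarrow0$. For each $\sigma$ the function $\chi(\delta)|h|e^{\lambda\psi}$ tends to zero at $bD$, so it has a maximum point $a$. Since $\chi(v)$ increases to $v^m$, we get (1). For (2), choose $r_\lambda$ so that $e^{\lambda\psi}$ varies by a factor of at most $2$ on balls of radius $r_\lambda$.

At $a$, the complex Hessian of $\log|h|+\log\chi(\delta)+\lambda\psi$ is nonpositive. The first term is plurisubharmonic. On $T_a$, the Hessian of the second is $-(\chi'/\chi)(t)L_a$. This gives (3).
\end{proof}

\begin{rem}
Whenever we use this proposition, the constants $C$ and $c$ are \emph{independent of $\lambda$}. The number $\lambda$ is fixed, and estimates are asserted for all points far enough along the sequence. Thus a constant depending on $\lambda$ can be absorbed by any quantity that tends to infinity. For large $\lambda$, part (3) gives
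\begin{equation}\label{eq-levi}
L_{x_0}(\eta,\eta)\ge c\lambda t|\eta|^2\qquad\text{if }x_0\in bD,\ |x_0-a|\le Ct,\ \eta\in T_{x_0}.
\end{equation}
We denote by $a_0$ the boundary point nearest to $a$.
\end{rem}

\subsection{A substitute for the Hopf lemma}
Without pseudoconvexity we cannot bound $\delta'\circ F$ from below directly. The next proposition shows that holomorphic functions behave as if we could. Part (2) is a variant of the principle that a disc tangent to the boundary forces holomorphic extension (compare \cite{BZ01}).

\begin{prop}\label{prop-hull}
Let $F:D\to D'$ be proper, holomorphic and H\"older continuous of order $\alpha\in(0,1]$.
\begin{enumerate}
\item There is $c>0$ such that for all $z\in D$ and $g\in\mathcal{O}(D')$,
\[
|g(F(z))|\le\sup\{|g(z')|:\delta'(z')\ge c\,\delta(z)\}.
\]
\item Suppose that $\alpha=1$, $z_0\in bD$ and $\delta'(F(z_0-v\nu(z_0)))=o(v)$ as $v\downarrow0$. Then every $g\in\mathcal{O}(D')$ is bounded near $F(z_0)$.
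\end{enumerate}
\end{prop}

\begin{proof}
Fix $z_0\in bD$ and put $e=\nu'(F(z_0))$. For a small fixed $r>0$ and $|\tau|\le1$, let
\[
\varphi(\tau)=F\bigl(z_0-r(1-\tau)\nu(z_0)\bigr),\qquad b(\tau)=(1-\tau)+(1-\tau)^{1+\alpha/2}.
\]
Outside any neighborhood of $\tau=1$, the function $\rho'\circ\varphi$ is bounded above by a negative constant, uniformly in $z_0$. We consider the discs
\[
\varphi_{s,y}=\varphi+s\,b\,e+y,\qquad s\in\mathbb{R},\ y\in\cx^n.
\]
The derivative of $\rho'$ at $\varphi(\tau)$ in a direction $y$ is $\re\langle y,e\rangle+O(|1-\tau|^\alpha|y|)$. On the unit circle near $1$ we have $\re b\le-c|1-\tau|^{1+\alpha/2}$. Hence there is $s_0>0$ such that for $0\le s\le s_0$ and $|\tau|=1$,
\[
\rho'(\varphi_{s,y}(\tau))\le\tfrac12\rho'(\varphi(\tau))+\re\langle y,e\rangle+C|y|\bigl(|1-\tau|^\alpha+|y|\bigr).
\]
Treating $\tau$ near $1$ and $\tau$ away from $1$ separately, we obtain, for each $c_1>0$,
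\begin{equation}\label{eq-discboundary}
\delta'(\varphi_{s,y}(\tau))\ge\tfrac12c_1|y|\quad\text{for }|\tau|=1,\qquad\text{if }\re\langle y,e\rangle\le-c_1|y|,
\end{equation}
provided $|y|$ is small in terms of $c_1$.

Fix $x\in(0,1)$ close to $1$, and let $P_x$ be harmonic measure on the unit circle. Both sides of
\begin{equation}\label{eq-poisson}
g(\varphi_{s,y}(x))=\int g(\varphi_{s,y}(\tau))\,dP_x(\tau)
\end{equation}
are real-analytic in $(s,y)$ on the open set $\mathcal U$ where $\varphi_{s,y}$ maps both $x$ and the unit circle into $D'$. The identity holds when the whole closed disc lies in $D'$. It therefore holds on each component of $\mathcal U$ containing such a disc.

Take $y=-s\,b(x)e$ with $0<s\le s_0$, so that $\varphi_{s,y}(x)=\varphi(x)$. This path lies in $\mathcal U$ by \eqref{eq-discboundary}. For very small $s$ the whole disc lies in $D'$, because near $\tau=1$ it has been pushed inward. So \eqref{eq-poisson} holds at $s=s_0$, where the boundary of the disc satisfies $\delta'\ge s_0(1-x)/2$. This proves (1) for $z$ near $bD$. For the other points (1) is trivial.

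For (2), choose $C_0$ so that $\varphi(x)$ lies in $V=D'\cap B(F(z_0),C_0(1-x))$. This set is connected when $x$ is close to $1$. By hypothesis, $\re\langle z'-\varphi(x),e\rangle\le o(1-x)$ for $z'\in V$. So the vectors $y=z'-\varphi(x)-s_0b(x)e$ satisfy the condition in \eqref{eq-discboundary}, with $c_1$ independent of $x$, and $|y|\ge c(1-x)$. Fix $x$ close enough to $1$. Since $\varphi_{s_0,y}(x)=z'$, formula \eqref{eq-poisson} bounds $g$ on $V$ by its maximum on a compact subset of $D'$.
\end{proof}

\section{The regularity theorems}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{thm-lip}}
We first check that a Lipschitz map transforms the Levi form in the usual way.

\begin{lem}\label{lem-lip}
Let $F:D\to D'$ be proper, holomorphic and Lipschitz.
\begin{enumerate}
\item $\rho'\circ F\in\mathcal{C}^1(\ol D)$, and $\rho'\circ F=\mu\rho$ with $\mu\ge0$ continuous on $\ol D$.
\item For $x_0\in bD$ there is a linear map $B:T_{x_0}\to T'_{F(x_0)}$ such that for $\eta\in T_{x_0}$, $x\in D$ and $s=|x-x_0|$,
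\[
|dF_x\eta-B\eta|\le C\bigl(s^{1/2}|L_{x_0}(\eta,\eta)|^{1/2}+s^{2/3}|\eta|\bigr).
\]
\item $L'_{F(x_0)}(B\eta,B\eta)=\mu(x_0)L_{x_0}(\eta,\eta)$.
\item If $\mu(x_0)=0$, then every holomorphic function on $D$ is bounded near $x_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $\rho'\circ F$ vanishes on $bD$ and has bounded Laplacian. Elliptic regularity puts it in $\mathcal{C}^1(\ol D)$.

(2) Let $|\eta|=1$ and $\beta=|L_{x_0}(\eta,\eta)|+s$. For $y\in D$ with $|y-x_0|\le Cs$, put $\eta(y)=\eta-2\partial\rho_y(\eta)\nu(y)\in T_y$. On the disc
\[
\tau\mapsto y+\tau\eta(y)-\tau^2(\partial^2_{\eta(y)}\rho)(y)\,\nu(y)
\]
we have $\rho\le-\delta(y)+C\beta|\tau|^2+C|\tau|^3$. Cauchy's estimate for the bounded function $dF$ gives
\[
|\partial_{\eta(y)}dF(y)|\le C\bigl((\beta/\delta(y))^{1/2}+\delta(y)^{-1/3}\bigr).
\]
By the symmetry of second derivatives, the gradient of $y\mapsto dF_y\eta(y)$ obeys the same bound. Integrate along a path that goes inward to depth $Cs$, across, and out to $x_0$. This shows that $dF_y\eta(y)$ has a limit $B\eta$ at $x_0$ and gives the estimate. By (1), $B\eta\in T'_{F(x_0)}$.

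(3) For a large fixed $C_1$ and small $s$, the disc $\tau\mapsto x_0-C_1s^2\nu(x_0)+s\tau\eta$, $|\tau|\le1$, lies in $D$, and $\rho=O(s^2)$ on it. Consider the mean over its boundary minus the value at its center. For $\rho'\circ F$ this is $s^2L'(B\eta,B\eta)+o(s^2)$, by Green's formula and (2). For $\mu\rho$ it is $s^2\mu(x_0)L(\eta,\eta)+o(s^2)$.

(4) Since $F$ is a finite branched covering, each holomorphic function on $D$ satisfies a monic polynomial equation with coefficients in $F^*\mathcal{O}(D')$. The coefficients are bounded near $x_0$ by Proposition~\ref{prop-hull}(2).
\end{proof}

To prove Theorem~\ref{thm-lip} it suffices to show that $\delta^2|\nabla^kF|$ is bounded for every $k\ge4$. Suppose that this fails for some $k$, and put $h=\nabla^kF$. Since $|h|\le C\delta^{1-k}$, Proposition~\ref{prop-extremal} applies with $m=2$, $m_1=k-\frac12$ and $\psi=|z|^2$. Put $\eps=t^k|h(a)|$, so that $\eps\ge t^{k-2}$.

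The boundary points near which $h$ is unbounded form a compact set. It does not depend on $\lambda$, and $\mu>0$ on it by Lemma~\ref{lem-lip}(4). The points $a$ approach this set, so $\mu\ge c$ near $a$.

Let $\xi$ be transversal at $a_0$. Let $\Gamma$ be a slice in the direction $\xi$, at a point $x_0$, with $a=\Gamma(w_0)$ and $|w_0|\approx\im w_0\approx t$. Put $f=F\circ\Gamma$, and translate $D'$ so that $f(0)=0$. By \eqref{eq-levi} and Lemma~\ref{lem-lip}(3), the bounded map $B$ is bijective, and
\begin{equation}\label{eq-targetlevi}
|B\eta|^2\ge cL_{x_0}(\eta,\eta),\qquad L'_0(y,y)\ge c\lambda t|y|^2\quad(y\in T'_0).
\end{equation}

\subsubsection{Approximation by a polynomial}
Put $M(v)=|h(a)|\max\{(t/v)^2,(t/v)^{k-1/2}\}$, so that $|h|\le2M(\delta)$ on $D\cap B(a,r_\lambda)$. The function $vM(v)$ is decreasing. It dominates $\int_v^\infty M$, and for $v\le1$ it is at least $t^2|h(a)|$, which tends to infinity. Repeated integration along normals therefore gives $|\nabla^jF|\le C\delta M(\delta)$ near $a$, for $j<k$. With $r_1=t^{4/5}$, the chain rule yields
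\begin{equation}\label{eq-chain}
|f^{(k)}(w)|\le CM(v)\ \text{ on }Q_{4r_1},\qquad|\partial^k_\xi F(a)|\le C|f^{(k)}(w_0)|+Ct|h(a)|.
\end{equation}

Let $R\le\lambda$ be a large number and put $r=Rt$. The constants below do not depend on $R$. Let $P$ be the Taylor polynomial of $f$ of degree $k-1$ at $ir$. On $\ol{Q_{r_1}}$ we have
\begin{equation}\label{eq-taylor}
|f-P|\le C\eps R^{k-2}(1+|w|/r)^k,\qquad|f|+|P|\le Cr(1+|w|/r)^k.
\end{equation}
For the first bound, use the integral form of the remainder along a path that rises from $ir$ to height $|w|+r$, runs horizontally, and descends to $w$. The second follows from $|f(w)|\le C|w|$ and Cauchy's estimates.

\subsubsection{Extension of the conormal}
Put $e=2\nu'(0)$, so that $\cx^n=T'_0\oplus\cx e$. Near $0$ define a smooth map with values in $(T'_0)^*\times\cx$ by
\[
\Psi(z)=\Bigl(\frac{\partial\rho'_z}{\partial\rho'_z(e)}\Big|_{T'_0},\ \rho'(z)\Bigr).
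\]
Let $\Psi_d(z,\ol z)$ be its Taylor polynomial at $0$, of a large degree $d$ depending only on $k$. Its conjugate-linear part is $W\ol y=\bigl(L'_0(\cdot,y)|_{T'_0},\ol{\partial\rho'_0(y)}\bigr)$. This map is triangular, so \eqref{eq-targetlevi} gives
\begin{equation}\label{eq-winverse}
\|W^{-1}\|\le C/(\lambda t).
\end{equation}

For $\eta\in T_{x_0}$, let $\eta[w]$ be the Taylor polynomial of degree $d$ of $u\mapsto\eta(\Gamma(u))$, evaluated at $w$. Here $\eta(\cdot)$ is the tangential field from the proof of Lemma~\ref{lem-lip}. Let $B(w)\eta$ be the $T'_0$-component of $dF_{\Gamma(w)}\eta[w]$. Since $r_1^{2/3}=o(t^{1/2})$, Lemma~\ref{lem-lip}(2) and \eqref{eq-levi} show that
\[
|B(w)\eta-B\eta|=o\bigl(L_{x_0}(\eta,\eta)^{1/2}\bigr)\qquad\text{on }Q_{r_1}.
\]
By \eqref{eq-targetlevi}, $B(w)$ is invertible there and $\|B(w)^{-1}\|\le Ct^{-1/2}$.

Hence there is a unique covector $\pi(w)$ that takes the value $1$ on $e$ and annihilates all the vectors $dF_{\Gamma(w)}\eta[w]$. It is holomorphic on $Q_{r_1}$ and bounded by $Ct^{-1/2}$. By Lemma~\ref{lem-lip}(1), the boundary values of $\partial\rho'_{f(w)}(dF_{\Gamma(w)}\eta[w])$ on the diameter are $O(|u|^{d+1}|\eta|)$. So for $d$ large, the function $\Pi=(\pi|_{T'_0},0)$ satisfies
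\begin{equation}\label{eq-conormal}
\Pi=\Psi_d(f,\ol f)+O(t^{k+1})\qquad\text{almost everywhere on }(-r_1,r_1).
\end{equation}

\subsubsection{Reflection}
Write $P^*(w)=\ol{P(\ol w)}$ and define
\[
U=W^{-1}\bigl(\Pi-\Psi_d(f,P^*)\bigr).
\]
This function is holomorphic on $Q_{r_1}$ and bounded by a fixed power of $1/t$. By \eqref{eq-taylor}, \eqref{eq-winverse} and \eqref{eq-conormal}, its boundary values on the diameter satisfy
\begin{equation}\label{eq-jump}
\bigl|U-\ol{(f-P)}\bigr|\le C\,\frac R\lambda\,\eps R^{k-2}(1+|u|/r)^{kd}.
\end{equation}
In particular $|U|\le C\eps R^{k-2}(1+|u|/r)^{kd}$ there. Now estimate the subharmonic function $\log|U|$ by harmonic measure in $Q_{r_1}$, seen from a point of $Q_{2r}$. On the diameter this measure is dominated by the Poisson kernel. The semicircle has measure $O(r/r_1)$, and $(r/r_1)\log(1/t)\to0$. We obtain $|U|\le C\eps R^{k-2}$ on $Q_{2r}$.

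Consider the function equal to $f-P$ on the upper half of the disc $|w|\le r$ and to $\ol{U(\ol w)}$ on the lower half. It is bounded by $C\eps R^{k-2}$, and by \eqref{eq-jump} its jump across the diameter is at most $C\eps R^{k-1}/\lambda$. It is the sum of a Cauchy integral over the circle and the Cauchy integral of the jump. Differentiating $k$ times at $w_0$ gives
\[
|f^{(k)}(w_0)|\le C\eps t^{-k}\bigl(R^{-2}+R^{k-1}/\lambda\bigr).
\]
By \eqref{eq-chain},
\[
|\partial_\xi^kF(a)|\le C\bigl(R^{-2}+R^{k-1}/\lambda+t\bigr)|h(a)|.
\]
This holds for all $\xi$ in a ball of radius $\frac12$. As $\partial_\xi^kF(a)$ is a polynomial in $\xi$, the same bound holds for $|\nabla^kF(a)|=|h(a)|$. Choosing first $R$ and then $\lambda$ large, we reach a contradiction. This proves Theorem~\ref{thm-lip}.\qed

\subsection{Preliminaries for Theorem~\ref{thm-holder}}
From now on $F$ and $G=F^{-1}$ are H\"older continuous of order $\alpha$, and we may assume $\alpha\le\frac12$. They extend to mutually inverse homeomorphisms of the closures.

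\subsubsection{Levi-nondegenerate points}
Let $\ell(x)$ be the determinant of $L_x|_{T_x}$. It is a smooth real function on $bD$. We use the following theorem of Bell \cite{Bel88} (see also \cite{BC88}): \emph{a CR homeomorphism between smooth pseudoconvex hypersurfaces of finite D'Angelo type in $\cx^n$ is a $\mathcal{C}^\infty$ diffeomorphism.}

\begin{lem}\label{lem-nondeg}
If $x\in bD$ and $\ell(x)\ne0$, then near $x$ the map $F$ is smooth up to the boundary and $dF$ is invertible.
\end{lem}

\begin{proof}
If $L_x|_{T_x}$ has a negative eigenvalue, then $F$ and $(dF)^{-1}$ extend holomorphically across $x$ by Lewy's theorem.

Suppose instead that $x$ is strictly pseudoconvex. The first case, applied to $G$, shows that $bD'$ is pseudoconvex near $x'=F(x)$. By Bell's theorem it remains to see that $x'$ has finite type; the same then holds at nearby points. Let $\sigma$ be a germ of a holomorphic curve of multiplicity $d$, with $\sigma(0)=x'$ and $\rho'(\sigma(\tau))=O(|\tau|^{Kd})$, where $K\geq2$. For small $s$, the disc
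\[
\varphi(\tau)=G\bigl(\sigma(s\tau)-Cs^{Kd}\nu'(x')\bigr),\qquad|\tau|\le1,
\]
lies in $D$ close to $x$, and $|\varphi(0)-x|\le Cs^{Kd\alpha}$. The Levi polynomial gives a pluriharmonic function that vanishes at $x$ and is at least $c|z-x|^2$ on $D$ near $x$. Its mean value property along $\varphi$ yields $|\varphi(\frac12)-x|\le Cs^{Kd\alpha/2}$. Applying $F$, we get $s^d\le Cs^{Kd\alpha^2/2}$. Thus $K\le2/\alpha^2$.
\end{proof}

\subsubsection{Choice of the extremal points}
We use $F$ to identify functions on $D$ and on $D'$. Thus $\delta'$ is a function on $D$, and $\nabla'g=(\nabla(g\circ G))\circ F$. Put
\[
\psi=|z|^2+|F|^2,\qquad N=(dF)^{-1},\qquad h=(\nabla^2N,\ \nabla'\nabla^2F).
\]
For holomorphic $g$ and $\lambda\ge0$, the function $|g|e^{\lambda\psi}$ is a supremum of moduli of holomorphic functions. Proposition~\ref{prop-hull}(1), applied to $F$ and to $G$, therefore gives
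\begin{equation}\label{eq-equiv}
\sup_D\,\phi(\delta)|g|e^{\lambda\psi}\approx\sup_D\,\phi(\delta')|g|e^{\lambda\psi}
\end{equation}
for every positive increasing $\phi$ with $\phi(2v)\le C\phi(v)$. The constants are independent of $\lambda$. The case $\lambda=0$, together with Cauchy's estimates on $D$ and $D'$, shows that
\begin{equation}\label{eq-crude}
|dF|+|N|\le C\delta^{\alpha-1},\qquad|h|\le C\delta^{\alpha-3}.
\end{equation}

Set
\[
\kappa=\alpha/4,\qquad\beta=\kappa/4.
\]
We shall prove that
\begin{equation}\label{eq-goal}
\delta^{2-\kappa}|h|\text{ is bounded.}
\end{equation}
Integrating twice then shows that $N$ is bounded, so that $G$ is Lipschitz. By Theorem~\ref{thm-lip}, $G$ is smooth up to the boundary, and by symmetry so is $F$. Thus \eqref{eq-goal} implies Theorem~\ref{thm-holder}.

Suppose that \eqref{eq-goal} fails. Apply Proposition~\ref{prop-extremal} with $m=2-\kappa$, $m_1=3-\kappa$ and $\lambda$ large. Put
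\[
\eps=t^3|h(a)|,\qquad\omega(v)=\eps\max\{(v/t)^\kappa,(v/t)^{1+\kappa}\}.
\]
Then $\eps\le Ct^\alpha$ and $\eps t^{-1-\kappa}\to\infty$.

\begin{lem}\label{lem-local}
On a ball about $a$ whose radius depends only on $\lambda$, we have
\begin{equation}\label{eq-local}
\delta^3|h|+\delta^2\bigl(|\nabla^2F|+|\nabla N|+|dF|\bigr)\le C\omega(\delta),\qquad\delta\bigl(|dF|+|N|\bigr)\le Ct^{-\kappa}\omega(\delta).
\end{equation}
Moreover $|\partial\rho_a(N(a)e)|\le C|e|$ for all $e\in\cx^n$.
\end{lem}

\begin{proof}
For $j=-1,0,1$ let $\|g\|_j=\sup_D\delta^j\chi(\delta)|g|e^{\lambda\psi}$. Since $m>1$, \eqref{eq-equiv} allows us to replace $\delta$ by $\delta'$ in each of these norms. We claim that
\begin{equation}\label{eq-norms}
\|\nabla'h\|_1+\|\nabla^2F\|_{-1}+\|\nabla N\|_{-1}\le C\|h\|_0.
\end{equation}
Choose collars of $bD$ and $bD'$ so thin that $e^{\lambda\psi}$ varies by a factor of at most $2$ over distances comparable to their width. In the collars, the first term is handled by Cauchy's estimate on $D'$. The second and third are handled by integration along the normals of $D'$ and of $D$ respectively, using $\int_v^\infty ds/\chi(s)\le Cv/\chi(v)$. The remaining compact sets contribute a constant depending on $\lambda$, which is absorbed because $\|h\|_0\to\infty$. This proves \eqref{eq-norms}.

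The norm $\|h\|_0$ is attained at $a$, so \eqref{eq-norms} gives the bounds for $h$, $\nabla^2F$ and $\nabla N$ in \eqref{eq-local}. We now integrate the decreasing function $\omega(v)/v^2$ along normals. This gives $|dF|\le C\omega(\delta)/\delta^2$, and also
\[
|dF|+|N|\le C\omega(\delta)/\delta+C\eps t^{-1-\kappa}.
\]
Since $\omega(v)/v\ge\eps/t$, \eqref{eq-local} follows.

Finally, the derivative of $\log|h|+\log\chi(\delta)+\lambda\psi$ in the direction $N(a)e$ vanishes at $a$. By \eqref{eq-norms} the first term contributes $O(|e|/t)$. By \eqref{eq-crude} the third contributes $O(\lambda t^{\alpha-1}|e|)$. The second has modulus at least $m|\partial\rho_a(N(a)e)|/t$.
\end{proof}

\subsubsection{Definitions of $X$ and $S$}
Let $\xi$ be transversal at $a_0$, and let $e$ be transversal at $F(a_0)$. A dot will denote $\partial_\xi$. Choose a holomorphic affine function $l$ with $\re l(F(a_0))=0$ such that, for $E=\exp(l)\,e$, the smooth function
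\[
\vartheta=\arg\partial\rho'(E)
\]
vanishes at $F(a_0)$ together with its differential.

Since $\partial_{\bar\xi}\rho\ne0$ near $a_0$, we can determine smooth covector fields $\zeta_1,\dots,\zeta_{10}$ successively so that
\[
\zeta=\partial\rho+\sum_{j=1}^{10}\rho^j\zeta_j\quad\text{satisfies}\quad\partial_{\bar\xi}\zeta=O(\rho^{10}).
\]
Define
\[
X=N\cdot(E\circ F),\qquad S=\zeta(X).
\]
Thus $X$ is the holomorphic vector field on $D$ that corresponds to $E$, and $S$ is essentially its normal component. We work in the regions
\[
\cN_j=\{x:|x-a|<jt^\beta,\ t/j<\delta(x)<jt\},\qquad j=2,3.
\]
By \eqref{eq-crude} and \eqref{eq-local}, on $\cN_3$ we have
\begin{equation}\label{eq-X}
\begin{gathered}
t|X|\le C\min\{t^\alpha,\eps t^{-\kappa}\},\qquad t^2|\dot X|+t^3|\ddot X|\le C\eps,\\
t^3\ddot X=t^3\ddot N\cdot(E\circ F)+o(\eps).
\end{gathered}
\end{equation}
The last assertion of Lemma~\ref{lem-local} gives
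\begin{equation}\label{eq-Sa}
|S(a)|\le C.
\end{equation}

\subsection{Proof of Theorem~\ref{thm-holder}}
We shall show that $\ddot X$ is so nearly complex tangential that its flow stays very close to the level set $\delta=t$. At an extremal point this forces $\ddot X$ to be small.

\subsubsection{Step 1: Reflection of the normal component}

\begin{lem}\label{lem-S}
On $\cN_3$,
\[
|S|\le Ct^{-\beta},\qquad t|\dot S|\le Ct^{\alpha-\beta},\qquad t^2|\ddot S|\le C\eps\bigl(|S|\,|F-F(a)|+t^\kappa\bigr).
\]
\end{lem}

\begin{proof}
Let $x\in\cN_3$. It lies on a slice in the direction $\xi$ at a point $x_0$ with $|x-x_0|\le Ct$. By \eqref{eq-levi}, $\ell(a_0)\ge t^{n-1}$. Apply Lemma~\ref{lem-zeros} to $\ell$ along the geodesic of $bD$ from $a_0$ through $x_0$. It gives a point $x_1\in bD$ with $|x_1-x_0|\le t^{10}$ and $|\ell(x_1)|\ge t^K$, where $K$ depends only on $n$ and $\beta$. Translating $x$ by $x_1-x_0$ changes $F$, $S$, $\dot S$ and $\ddot S$ by $O(t^6)$. We may therefore assume that $x_0=x_1$.

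Let $\Gamma$ be the slice, so that $x=\Gamma(w_0)$ with $|w_0|\approx\im w_0\approx t$. Put
\[
r=t^\beta,\qquad f=F\circ\Gamma,\qquad\theta=\vartheta\circ f,\qquad\cH(w)=\frac1\pi\int_{-r}^r\frac{\theta(u)}{u-w}\,du.
\]
Since $\theta$ is H\"older continuous, $\cH$ is continuous and bounded on $\ol{Q_{r/2}}$, and $\im\cH=\theta$ on the diameter.

By Lemma~\ref{lem-zeros} again, $\ell\circ\Gamma$ has only finitely many zeros in $[-r,r]$. At every other point of this interval, Lemma~\ref{lem-nondeg} shows that $F^*\partial\rho'$ is a positive multiple of $\partial\rho$. So $S\circ\Gamma$ is continuous up to such a point and has argument $\theta$ there. Hence
\[
\cR=e^{-\cH}\,S\circ\Gamma
\]
is real on the diameter outside a finite set. Extend it to $|w|<r/2$ by $\cR(\ol w)=\ol{\cR(w)}$. By \eqref{eq-crude}, $|\cR|\le C|v|^{\alpha-1}$. The integral of $|\cR|$ over a circle of radius $s$ about an exceptional point is thus $O(s^\alpha)$, so these points contribute nothing to the distribution $\dbar\cR$. By the choice of $\zeta$, this distribution is a function with bounded $\mathcal{C}^3$ norm. Interior estimates for $\dbar$ now give
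\begin{equation}\label{eq-R}
|\partial_w^j\cR(w_0)|\le Cr^{-1-j},\qquad j=0,1,2.
\end{equation}

Next we estimate the derivatives of $\cH$. For $|u|\le r$ put $s=|u|+t$. Integrate \eqref{eq-crude} and \eqref{eq-local} along a path from $w_0$ to height $s$, across, and down to $u$. This gives
\begin{equation}\label{eq-fosc}
\begin{gathered}
|f(u)-f(w_0)|\le C\min\{s^\alpha,t^{-\kappa}\omega(s)\},\\
|f(u)-f(w_0)-f'(w_0)(u-w_0)|\le C\omega(s).
\end{gathered}
\end{equation}
Subtracting the constant $\theta(w_0)$ from $\theta$ changes $\cH'(w_0)$ by $O(1/r)$. The first line of \eqref{eq-fosc} therefore yields
\begin{equation}\label{eq-H1}
t|\cH'(w_0)|\le C\min\{t^\alpha,\eps t^{-2\kappa}\}.
\end{equation}
Put $\sigma=|F(x)-F(a)|+t^\alpha$. By the choice of $E$, the differential of $\vartheta$ at $F(x)$ is $O(\sigma)$. By Taylor's formula and \eqref{eq-fosc}, $\theta(u)$ differs from an affine function of $u$ by at most
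\[
C\bigl(\sigma+s^\alpha t^{-\kappa}\bigr)\omega(s).
\]
The affine function has slope $O(\eps t^{-1-\kappa})$. Its contribution to $t^2\cH''(w_0)$ comes from the endpoints $\pm r$ and is $O(t^2r^{-2}+\eps t^{1-\kappa}r^{-1})$. We integrate the remainder against $t^2s^{-3}$ and use $\alpha+\kappa<1$. The result is
\begin{equation}\label{eq-H2}
t^2|\cH''(w_0)|\le C\eps\bigl(|F(x)-F(a)|+t^{3\kappa}\bigr).
\end{equation}

Now differentiate $S\circ\Gamma=e^{\cH}\cR$. The first two assertions follow from \eqref{eq-R} and \eqref{eq-H1}. For the third, we have
\[
t^2|\ddot S(x)|\le C|S(x)|\bigl(t^2|\cH''|+t^2|\cH'|^2\bigr)+Ct^2r^{-2}|\cH'|+Ct^2r^{-3},
\]
with the derivatives of $\cH$ taken at $w_0$. By \eqref{eq-H1}, $t^2|\cH'|^2\le C\eps t^{2\kappa}$. Since $\eps\ge t^{1+\kappa}$, the last two terms are $O(\eps t^\kappa)$. Together with \eqref{eq-H2} and $|S|\le Ct^{-\beta}$, this proves the lemma.
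\end{proof}

\subsubsection{Step 2: A nearly tangential vector field}
Write $\partial\rho=\zeta+\delta\Lambda$, where $\Lambda$ is a smooth covector field. Differentiating $S=\zeta(X)$ twice gives
\begin{equation}\label{eq-rhoX}
\partial\rho(\ddot X)=\ddot S-2\dot\zeta(\dot X)-\ddot\zeta(X)+\delta\Lambda(\ddot X).
\end{equation}
We freeze coefficients at $a$ and define the holomorphic vector field
\[
Z=t^3\ddot X+2t\bigl(2\dot\zeta_a(t^2\dot X)-\Lambda_a(t^3\ddot X)\bigr)\nu(a).
\]

\begin{lem}\label{lem-Z}
On $\cN_2$,
\begin{gather}
|\partial\rho(Z)|\le C\eps t\bigl(|x-a|+|S|\,|F-F(a)|+t^\kappa\bigr)+C\eps|\delta-t|,\label{eq-Znormal}\\
Z=t^3\ddot N\cdot(E\circ F)+o(\eps),\qquad dF\,Z=-t^3\partial_X\ddot F+o(\eps).\label{eq-Zsize}
\end{gather}
In particular $|Z|+|dF\,Z|\le C\eps$ there.
\end{lem}

\begin{proof}
The second summand of $Z$ cancels the second and fourth terms of \eqref{eq-rhoX}, up to the errors made by freezing the coefficients and replacing $\delta$ by $t$. So \eqref{eq-Znormal} follows from Lemma~\ref{lem-S} and \eqref{eq-X}.

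That summand is $O(t\eps)$, and its image under $dF$ is $O(t^\alpha\eps)$. In view of \eqref{eq-X}, it remains to compute $dF\,\ddot X$. Differentiating $dF\,X=E\circ F$ twice gives
\[
dF\,\ddot X=-\partial_X\ddot F-2\partial_{\dot X}\dot F+\partial_\xi^2(E\circ F).
\]
The last term is $O(\eps t^{-2})$.

To estimate the middle term, let $Y=t^2\dot X$. On $\cN_3$ we have $|Y|\le Ct^\alpha$ and
\[
|\partial\rho(Y)|=t^2|\dot S-\dot\zeta(X)+\delta\Lambda(\dot X)|\le Ct^{1+\alpha-\beta}.
\]
So the flow of $Y$ from a point of $\cN_2$ stays in $\cN_3$ for complex times of modulus at most $t^{-2\kappa}$. There $t|\dot F|\le C\eps t^{-\kappa}$. Cauchy's estimate along the flow gives $t^3|\partial_{\dot X}\dot F|\le C\eps t^\kappa$, which proves \eqref{eq-Zsize}. The main terms in \eqref{eq-Zsize} are bounded by $Ct^3|h|\le C\eps$.
\end{proof}

\subsubsection{End of the proof of Theorem~\ref{thm-holder}}
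Let $\varphi(s)$, $s\in\cx$, be the integral curve of $Z/\eps$ with $\varphi(0)=a$. As long as it stays in $\cN_2$, we have $|\varphi(s)-a|+|F(\varphi(s))-F(a)|\le C|s|$. By \eqref{eq-Znormal} and Gronwall's inequality along rays,
\begin{equation}\label{eq-level}
|\delta(\varphi(s))-t|\le Ct\Bigl(\bigl(1+\max_{|s'|\le|s|}|S(\varphi(s'))|\bigr)|s|^2+t^\kappa|s|\Bigr).
\end{equation}
Since $|S|\le Ct^{-\beta}$, it follows that $\varphi$ exists and stays in $\cN_2$ for $|s|\le ct^\beta$.

On the disc of half this radius, Cauchy's estimates for $\varphi$ and $X\circ\varphi$ bound the derivatives of order $j$ of $S\circ\varphi$ by $C_jt^{-1-j\beta}$. By Lemma~\ref{lem-interp}, the gradient of $S\circ\varphi$ is at most $Ct^{-3\beta}$ for $|s|\le ct^\beta/4$. Put $\tau=t^{3\beta}$. By \eqref{eq-Sa}, $|S\circ\varphi|\le C$ for $|s|\le\tau$. As $t^\kappa\le\tau$, \eqref{eq-level} improves to
\[
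|\delta(\varphi(s))-t|\le Ct\tau^2\qquad(|s|\le\tau).
\]

We now average $\log|h|+\log\chi(\delta)+\lambda\psi$ over the circle $\varphi(\{|s|=\tau\})$. The mean of the first term is at least $\log|h(a)|$. The second term is at least $\log\chi(t)-C\tau^2$. By Parseval's identity, the mean of $\psi$ is at least
\[
\psi(a)+\tau^2\eps^{-2}\bigl(|Z(a)|^2+|dF_aZ(a)|^2\bigr).
\]
Since $a$ is a maximum point, we conclude that
\[
|Z(a)|^2+|dF_aZ(a)|^2\le C\eps^2/\lambda.
\]
The vector $E(F(a))$ is $e$ times a scalar of modulus $1+o(1)$. So \eqref{eq-Zsize} gives
\[
|\partial_\xi^2N(a)\,e|+|\partial_{N(a)e}\partial_\xi^2F(a)|\le\bigl(C\lambda^{-1/2}+o(1)\bigr)|h(a)|.
\]
This holds uniformly for $\xi$ and $e$ in balls of radius $\frac12$. The two vectors on the left are polynomials in $(\xi,e)$ whose coefficients are, up to fixed factors, the components of $h(a)$. Therefore $|h(a)|\le(C\lambda^{-1/2}+o(1))|h(a)|$, which is impossible for large $\lambda$. This proves \eqref{eq-goal}, and with it Theorem~\ref{thm-holder}.\qed

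\section{Applications}\label{sec-applications}

\subsection{Proof of Corollary~\ref{cor-intro}}
Assume (4). Then $F$ extends to a diffeomorphism between neighborhoods of the closures, and $\dbar F$ vanishes to infinite order on $\ol D$. Pull-back preserves Sobolev spaces and supports. It commutes with $\dbar$, both on the domains and on currents supported in their closures. This gives (1) and (3). Clearly (3) implies (2).

If (2) holds, the components of $F$ and $F^{-1}$ lie in $W^s$. They are H\"older continuous by the Sobolev embedding theorem, and Theorem~\ref{thm-holder} gives (4).

If (1) holds, the case $p=q=0$ shows that $|\det dF|$ is bounded above and below. The case $(p,q)=(1,0)$ then shows that $dF$ and $dF^{-1}$ are bounded. Again Theorem~\ref{thm-holder} gives (4).\qed

\subsection{One Sobolev estimate in place of Condition R}
The theorem of Bell and Ligocka \cite{BL80} requires estimates of all orders for the Bergman projections. One order is now enough.

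\begin{cor}
Suppose that the Bergman projections $P$ and $P'$ of smooth domains $D,D'\subset\cx^n$ are bounded on $W^s$ for one integer $s\ge n+2$. Then every biholomorphism $F:D\to D'$ extends to a $\mathcal{C}^\infty$ diffeomorphism of the closures.
\end{cor}

\begin{proof}
We obtain a Lipschitz estimate by the method of \cite{BL80}. By Bell's lemma \cite{Bel81}, each polynomial is the Bergman projection of a smooth function that vanishes to order $s$ on $bD'$. Since $W^s\subset\mathcal{C}^1(\ol{D'})$, there are test functions $\phi_0,\dots,\phi_n$ whose projections $g_0,\dots,g_n$ are as close as we like to $1,z_1,\dots,z_n$ in $\mathcal{C}^1(\ol{D'})$. With $J=\det dF$, the transformation rule gives
\[
J\cdot(g_j\circ F)=P\bigl(J\cdot(\phi_j\circ F)\bigr)\in\mathcal{C}^1(\ol D).
\]
So $J$ is bounded, and by symmetry so is $1/J$. The map $\Phi=(g_1/g_0,\dots,g_n/g_0)$ is bi-Lipschitz, and $\Phi\circ F\in\mathcal{C}^1(\ol D)$. Hence $F$ is Lipschitz, and by symmetry so is $F^{-1}$. Theorem~\ref{thm-holder} applies.
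\end{proof}

\subsection{CR homeomorphisms of compact hypersurfaces}

\begin{cor}
Let $f:M\to M'$ be a CR homeomorphism between compact connected smooth real hypersurfaces in $\cx^n$, $n\ge2$. If $f$ and $f^{-1}$ are H\"older continuous, then $f$ is a $\mathcal{C}^\infty$ diffeomorphism.
\end{cor}

\begin{proof}
Let $D$ and $D'$ be the domains bounded by $M$ and $M'$. By the Hartogs--Bochner theorem, $f$ extends to a holomorphic map $F$ on $D$. Being the harmonic extension of $f$, it is H\"older continuous. The closure of each fiber of $F$ meets $M$ in at most one point. By the maximum principle the fibers are discrete, so $F$ is open.

The degree of $F$ is $0$ over the complement of $\ol{D'}$ and $\pm1$ over $D'$, and local degrees are positive. Hence $F$ maps $D$ biholomorphically onto $D'$. Its inverse has boundary values $f^{-1}$, so it is also H\"older continuous. Theorem~\ref{thm-holder} applies.
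\end{proof}

\appendix
\section{Two real-variable lemmas}

Both facts below are of a standard kind. We state them in the uniform form used above.

\begin{lem}\label{lem-zeros}
Let $K,\beta,C_0>0$, and let $J$ be a positive integer with $J\beta\ge K$. Let $g$ range over a bounded set of real functions in $\mathcal{C}^\infty[-1,1]$. If $t$ is small and $|g(0)|\ge t^K$, then $g$ has at most $J$ zeros in $I=[-C_0t^\beta,C_0t^\beta]$. Moreover, every subinterval of $I$ of length $s$ contains a point where $|g|\ge c\,t^Ks^J$.
\end{lem}

\begin{proof}
Put $r=C_0t^\beta$, and choose $j\le J$ maximizing $|g^{(j)}(0)|(4r)^j$. Then $|g^{(j)}(0)|\ge t^K(4r)^{-j}$. For $u\in I$ and $t$ small, Taylor's formula gives
\[
|g^{(j)}(u)-g^{(j)}(0)|\le(e^{1/4}-1)|g^{(j)}(0)|+Cr^{J+1-j}\le\tfrac12|g^{(j)}(0)|.
\]
So $|g^{(j)}|\ge t^K/2$ on $I$. Rolle's theorem gives the first assertion. The mean value theorem for a difference of order $j$ gives the second.
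\end{proof}

\begin{lem}\label{lem-interp}
Let $0<t<1$, $\beta>0$ and $M\ge1$. Suppose that on a disc of radius $r$ a smooth function $g$ satisfies $|g|\le M$, and that its derivatives of each order $j$ are bounded by $C_jt^{-1}r^{-j}$. Then on the concentric disc of radius $r/2$ the gradient of $g$ is at most $CMt^{-\beta}/r$, where $C$ depends only on $\beta$ and the $C_j$.
\end{lem}

\begin{proof}
Choose $j$ with $j\beta\ge1$. On the disc of radius $t^\beta r/2$ about a given point, $g$ differs from its Taylor polynomial of degree $j$ by at most $C$. That polynomial is therefore bounded by $CM$ on this disc, and so its gradient at the center is at most $CMt^{-\beta}/r$.
\end{proof}

\end{document}
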